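\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Zeros of odd order of degree $4$ automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every cuspidal automorphic representation $\pi$ of
$\GL_4(\A_\Q)$, the complete $L$-function $\Lambda(s,\pi)$ vanishes to
odd order at infinitely many points.
\end{abstract}

\maketitle

\section{Introduction}
Booker \cite[Corollary~1.8]{B15} proved that every cuspidal $L$-function
of degree $3$ over $\Q$ has infinitely many non-trivial zeros of odd
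order. In degree $2$ it is known that infinitely many zeros are simple
\cite{B16,BCK}, and in any degree one expects all but finitely many to be
simple. For a general cuspidal $L$-function of degree $4$, however, it
does not seem to have been known, even on the Riemann hypothesis, that the
complete $L$-function is not the square of an entire function. In this
paper we settle the question of zeros of odd order in degree $4$:

\begin{Thm}\label{thm:main}
For every cuspidal automorphic representation $\pi$ of $\GL_4(\A_\Q)$,
infinitely many zeros of the complete $L$-function $\Lambda(s,\pi)$ have
odd order.
\end{Thm}

This applies, for example, to the symmetric cube of a non-CM newform of
weight at least $2$ \cite{KS}, and to the Rankin--Selberg product of two
non-dihedral newforms that are not twists of each other \cite{R}.

The strongest earlier result in this direction is due to Oliver
\cite[Corollary~1.3]{O}, who showed that if $n/2<k<n$ then a cuspidal
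$L$-function of degree $n$ has infinitely many non-trivial zeros of order
not divisible by $k$. Theorem~\ref{thm:main} lies at the excluded endpoint
$k=n/2$. We prove it in the following form, in which the condition on the
conductor is automatic when $k=2$ or $N=1$:

\begin{Thm}\label{thm:general}
Let $k\ge2$, and let $\pi$ be a cuspidal automorphic representation of
$\GL_{2k}(\A_\Q)$ whose conductor $N$ satisfies $N^{2/k}\in\Z$. Then
$\Lambda(s,\pi)$ has infinitely many zeros of order not divisible by $k$.
\end{Thm}

We do not estimate the number of these zeros, nor show that they lie on
the critical line.

As in \cite{B15,O}, we suppose the contrary and study
$A(s)=L(s,\pi)^{1/k}$, which is then holomorphic outside a horizontal
strip. In those papers the root has degree strictly between $1$ and $2$,
and is ruled out by the methods of Kaczorowski and Perelli (see
\cite{KP11}). Here it has degree $2$ and conductor
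$$
q=N^{1/k}.
$$
The functional equation alone is no longer an obstruction, since Hecke's
theory provides Dirichlet series of degree $2$ and any real conductor
$q\ge4$ (see \cite{KPR}). We therefore use the twists of $\pi$. They show
that an additive twist of $A(s)$ at a rational point is a combination of
$k$th roots of entire functions, so that it may branch on the critical
line but cannot have a pole there.

The Fourier series attached to $A(s)$ is approximately modular for the
group generated by
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\q&1\end{smallmatrix}\right)$. Our main
observation is that when $q$ is irrational, Pell's equation yields a
hyperbolic element of this group with \emph{rational} fixed points. The
absence of poles makes the normalized Fourier series decay at the
attracting fixed point. Approximate modularity then makes it small
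everywhere, which contradicts the Rankin--Selberg estimate. When $q$ is an
integer, we show instead that the hypothesis on the zeros passes to a
positive proportion of the character twists of $\pi$, and we exclude this
with the large sieve.

The use of approximate modularity to carry holomorphy from a Dirichlet
series to its twists is due to Conrey and Ghosh \cite{CG} and Booker
\cite{B03,B16}; versions for other $\Gamma$-factors appear in
\cite{BCK,KP15}. Kaczorowski, Perelli and Radziejewski \cite{KPR} iterated
such a relation along closed paths based at a cusp to exclude certain
conductors $q<4$. They also showed that no such paths exist for $q\ge4$,
whereas our path, based at a hyperbolic fixed point, has no restriction on
the size of $q$. The large sieve argument is in the spirit of Duke and
Iwaniec \cite{DI}, who estimated the coefficients of a Dirichlet series
from the functional equations of its twists.

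\subsection{Overview}
We write $s=\sigma+it$ and $e(z)=e^{2\pi iz}$, and $z=x+iy$ denotes a
point of the upper half-plane $\HH$. For a function $h(s)$ we put
$\overline{h}(s)=\overline{h(\bar{s})}$. Implied constants may depend on
$\pi$.

Let $\pi$ be a cuspidal automorphic representation of $\GL_{2k}(\A_\Q)$,
$k\ge2$, of conductor $N$. With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, we
have
$$
L(s,\pi)=\prod_p\prod_{j=1}^{2k}\bigl(1-\beta_j(p)p^{-s}\bigr)^{-1}
\quad\text{and}\quad
\Lambda(s,\pi)=L(s,\pi)\prod_{j=1}^{2k}\Gamma_\R(s+\mu_j).
$$
Twisting by a power of $|\det|$ only translates the zeros, so we assume
that $\pi$ is unitary and that $\sum_j\mu_j\in\R$. We need the following
standard facts; see \cite{GJ}, \cite{JS}, \cite[\S2 and Appendix]{RS} and
\cite[Chapter~5]{IK}.
\begin{itemize}
\item[(i)] $\Lambda(s,\pi)$ and $L(s,\pi)$ are entire, the latter has
polynomial growth in vertical strips, and
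\begin{equation}\label{eq:FE}
\Lambda(s,\pi)=\epsilon N^{\frac12-s}\overline{\Lambda(1-\bar{s},\pi)},
\quad\text{where }|\epsilon|=1.
\end{equation}
\item[(ii)] $|\beta_j(p)|<\sqrt{p}$ for all $j$ and $p$.
\item[(iii)] For any Dirichlet character $\chi$, the twist
$\pi\otimes\chi$ by the associated id\`ele class character is unitary and
cuspidal. Its parameters $\mu_j$ depend only on $\pi$ and $\chi(-1)$, and
have the same imaginary parts as those of $\pi$.
\item[(iv)] If $\chi$ is primitive of conductor $m$ coprime to $N$, then
$\pi\otimes\chi$ has conductor $Nm^{2k}$ and local parameters
$\chi(p)\beta_j(p)$, and $L(s,\pi\otimes\chi)\ll(m(2+|t|))^{O(1)}$ for
$-1\le\sigma\le3$.
\item[(v)] (Strong multiplicity one.) The $L$-functions of non-isomorphic
cuspidal representations have different Euler factors at infinitely many
primes.
\end{itemize}
Further, put $b(p^\nu)=\sum_j\beta_j(p)^\nu$, so that
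$-\frac{L'}{L}(s,\pi)=\sum_n\Lambda(n)b(n)n^{-s}$, with $\Lambda(n)$ the
von Mangoldt function. The prime number theorem for
$L(s,\pi\times\tilde\pi)$ \cite[Lemma~5.2]{LY} states that
\begin{equation}\label{eq:RS}
\sum_{n\le X}\Lambda(n)|b(n)|^2\sim X\quad\text{as }X\to\infty.
\end{equation}
In particular, the Dirichlet series for $\log L(s,\pi)$ converges
absolutely for $\sigma>1$, and hence so does
$$
A(s)=\exp\!\left(\frac1k\log L(s,\pi)\right)=\sum_{n=1}^\infty a(n)n^{-s}.
$$

The coefficients $a(n)$ are multiplicative. Their mean square is small,
but not very small:
\begin{equation}\label{eq:upper}
\sum_{n\le X}|a(n)|^2\ll\frac{X}{\sqrt{\log X}}\quad\text{for }X\ge2,
\end{equation}
while
\begin{equation}\label{eq:lower}
\sum_{n\le X}|a(n)|^2\ne O(X^{\frac14}).
\end{equation}
The proof of \eqref{eq:upper} follows a familiar pattern (cf.\
\cite[Theorem~01]{HT}). We have
$ka(n)\log n=\sum_{d\mid n}\Lambda(d)b(d)a(n/d)$ and
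$\sum_{d\mid n}\Lambda(d)=\log n$. Since $k\ge2$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq:CS}
|a(n)|^2\log n\le\frac14\sum_{d\mid n}\Lambda(d)|b(d)|^2|a(n/d)|^2.
\end{equation}
Thus $S(\sigma)=\sum_{n\le X}|a(n)|^2n^{-\sigma}$ satisfies
$-\frac{S'}{S}(\sigma)\le\frac14\sum_d\Lambda(d)|b(d)|^2d^{-\sigma}$ for
$\sigma>1$. By \eqref{eq:RS}, the last series is asymptotic to
$(\sigma-1)^{-1}$ as $\sigma\to1^+$, and it decays exponentially as
$\sigma\to\infty$. Integrating, we get $S(\sigma)\ll(\sigma-1)^{-1/2}$ for
$1<\sigma\le3$, uniformly in $X$. The choice $\sigma=1+1/\log X$ shows
that $\sum_{n\le X}|a(n)|^2/n\ll\sqrt{\log X}$. Summing \eqref{eq:CS} over
$n\le X$ and using \eqref{eq:RS} again, we obtain
$\sum_{n\le X}|a(n)|^2\log n\ll X\sqrt{\log X}$, and partial summation
gives \eqref{eq:upper}.

If \eqref{eq:lower} were false, we would have $a(n)\ll n^{1/8}$. The
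series $\sum_\nu a(p^\nu)w^\nu$, whose $k$th power is
$\prod_j(1-\beta_j(p)w)^{-1}$, would then converge for $|w|<p^{-1/8}$, so
that $|\beta_j(p)|\le p^{1/8}$. Hence the proper prime powers would
contribute $O(X^{3/4})$ to \eqref{eq:RS}. Since $b(p)=ka(p)$, the primes
would contribute $O(X^{1/4}\log X)$, which is a contradiction.

Now define
$$
f(z)=\sum_{n=1}^\infty a(n)e(nz),\quad
f^*(z)=\sum_{n=1}^\infty\overline{a(n)}e(nz)
\quad\text{and}\quad
F(z)=\sqrt{y}\,|f(z)|.
$$
If only finitely many zeros of $\Lambda(s,\pi)$ have order not divisible
by $k$, then there is a number $T_0\ge1$ for which the following
hypothesis holds:
\begin{itemize}
\item[(H)] \emph{$|\Im(\mu_j)|<T_0$ for every $j$, and $|\Im(\rho)|<T_0$
for every zero $\rho$ of $\Lambda(s,\pi)$ whose order is not divisible by
$k$.}
\end{itemize}
Our first proposition is the approximate modularity relation.

\begin{Prop}\label{prop:mod}
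Assume {\rm(H)}, and let $C>1$. For all $z\in\HH$ with
$C^{-1}\le|z|\le C$, we have
$$
f(z)=\frac{\omega}{\sqrt{q}\,z}f^*\!\left(-\frac1{qz}\right)
+O_C\bigl(y^{-\frac18}\bigr),
$$
where $\omega$ has modulus $1$ and depends only on whether $x<0$ or
$x\ge0$.
\end{Prop}

The second expresses the absence of poles of the additive twists. It does
not require (H).

\begin{Prop}\label{prop:decay}
Let $\alpha\in\Q$, and suppose that $F(\alpha+iy)$ is bounded as
$y\to0^+$. Then $F(z)\to0$ as $z\to\alpha$ within any fixed sector
$y\ge\delta|z-\alpha|$, $\delta>0$.
\end{Prop}

The other two are needed only when $q$ is an integer. We say that $\pi$ is
\emph{divisible above $T_0$} if every zero of $L(s,\pi)$ with $t>T_0$ has
order divisible by $k$, and likewise for the twists of $\pi$.

\begin{Prop}\label{prop:twists}
Assume {\rm(H)}, and suppose that $q\in\Z$. For every primitive character
$\chi$ of conductor coprime to $N$, there is a character $\psi$ modulo $q$
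such that $\pi\otimes\psi\chi$ is divisible above $T_0$.
\end{Prop}

\begin{Prop}\label{prop:sieve}
Fix any $T_0>0$. Let $\mathcal{F}(Q)$ be the set of primitive characters
$\chi$, with conductor in $(Q,2Q]$ and coprime to $N$, such that
$\pi\otimes\chi$ is divisible above $T_0$. Then, as $Q\to\infty$,
$$
\#\mathcal{F}(Q)\ll\frac{Q^2(\log\log Q)^6}{(\log Q)^{1/8}}.
$$
\end{Prop}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:general}}
Theorem~\ref{thm:main} is the case $k=2$ of Theorem~\ref{thm:general},
which we now deduce from the four propositions. Suppose that $q^2\in\Z$
and that (H) holds.

First let $q$ be an integer. There are $\gg Q^2$ primitive characters
$\chi$ with conductor in $(Q,2Q]$ and coprime to $N$. By
Proposition~\ref{prop:twists}, for each of them some
$(\pi\otimes\psi)\otimes\chi$, with $\psi$ modulo $q$, is divisible above
$T_0$. Each of the finitely many representations $\pi\otimes\psi$ is
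unramified at the primes not dividing $N$. Applying
Proposition~\ref{prop:sieve} to them, we find that there are only $o(Q^2)$
such $\chi$, a contradiction.

Now let $q$ be irrational. Choose positive integers $u,v$ with
$u^2-q^2v^2=1$, and put
\begin{equation}\label{eq:gamma}
\gamma=
\begin{pmatrix}1&0\\q&1\end{pmatrix}
\begin{pmatrix}1&-v\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-2q&1\end{pmatrix}
\begin{pmatrix}1&v\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\q&1\end{pmatrix}
=(1+2q^2v^2)I+2qv\begin{pmatrix}1&v\\q^2v&-1\end{pmatrix}.
\end{equation}
The last matrix has eigenvectors $(v,\pm u-1)^T$ with eigenvalues $\pm u$,
and the corresponding eigenvalues of $\gamma$ are $(u\pm qv)^2$. Hence
$\gamma$ fixes the rational points
$$
\alpha=\frac{v}{u-1}>0\quad\text{and}\quad\alpha'=-\frac{v}{u+1}<0,
$$
and we have
\begin{equation}\label{eq:conj}
\phi(\gamma z)=\lambda^{-1}\phi(z),\quad\text{where}\quad
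\phi(z)=\frac{z-\alpha}{z-\alpha'}\quad\text{and}\quad\lambda=(u+qv)^4>1.
\end{equation}

All entries of $\gamma$ are positive, so $\gamma$ maps the right
half-plane into the disc with diameter
$[\gamma(0),\gamma(\infty)]\subset(0,\infty)$. We may therefore fix $C>2$
so large that $C^{-1}<\alpha<C$ and the set
$$
K=\{x+iy:C^{-1}\le x\le C,\ 0<y\le C\}
$$
satisfies $\gamma K\subseteq K$. On $K$ we have $|z-\alpha'|\asymp1$, so
that $|\phi(z)|\asymp|z-\alpha|$ and $\Im(\phi(z))\asymp y$. By
\eqref{eq:conj}, it follows that
\begin{equation}\label{eq:orbit}
|\gamma^jz-\alpha|\asymp\lambda^{-j}|z-\alpha|
\quad\text{and}\quad
\Im(\gamma^jz)\asymp\lambda^{-j}y,
\quad\text{uniformly for }z\in K,\ j\ge0.
\end{equation}

Next we show that $F$ is nearly invariant under $\gamma$. Put
$F^*(z)=\sqrt{y}\,|f^*(z)|$. Proposition~\ref{prop:mod} gives
$F(z)=F^*(-1/(qz))+O(y^{3/8})$ when $|z|\asymp1$. If $w=z/(\ell qz+1)$
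with $\ell\in\Z$, then $-1/(qw)=-1/(qz)-\ell$ and $\Im(w)=y|w/z|^2$. Since
$F^*$ has period $1$, we conclude that
\begin{equation}\label{eq:step}
F(w)=F(z)+O(y^{\frac38})\quad\text{and}\quad\Im(w)\asymp y,
\quad\text{provided that }|z|\asymp1\text{ and }|w|\asymp1.
\end{equation}
Now take $z\in K$ and apply the five factors in \eqref{eq:gamma} one after
another. Up to sign, each point that arises is a quotient of two of the
expressions
\begin{gather*}
1,\quad z,\quad qz+1,\quad(1+qv)z+v,\quad(q+2q^2v)z+(2qv-1),\\
(1+2qv+2q^2v^2)z+2qv^2,\quad 2q^3v^2z+(1-2qv+2q^2v^2).
\end{gather*}
These have non-negative coefficients, so each has modulus $\asymp1$ on
$K$. Thus \eqref{eq:step} applies to the three lower triangular factors,
while the two translations leave $F$ unchanged. Hence
$F(\gamma z)=F(z)+O(y^{3/8})$ for $z\in K$. Iterating, and summing the
errors by means of \eqref{eq:orbit}, we obtain
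\begin{equation}\label{eq:invariance}
F(\gamma^jz)=F(z)+O(y^{\frac38}),
\quad\text{uniformly for }z\in K,\ j\ge0.
\end{equation}

For a sufficiently small fixed $r>0$, the set
$$
K_0=\bigl\{z\in\HH:r/\lambda\le|\phi(z)|\le r,\
\tfrac\pi4\le\arg\phi(z)\le\tfrac\pi2\bigr\}
$$
is a compact subset of $K$, so $F$ is bounded on it. We have
$\phi(\alpha+iy)=iy/(\alpha-\alpha'+iy)$, so by \eqref{eq:conj}, for every
small $y>0$ the point $\alpha+iy$ lies in $\gamma^jK_0$ for some $j\ge0$.
By \eqref{eq:invariance}, $F(\alpha+iy)$ is therefore bounded as
$y\to0^+$, and Proposition~\ref{prop:decay} applies.

For each fixed $z\in K$, \eqref{eq:orbit} shows that $\gamma^jz$ tends to
$\alpha$ within a sector, so $F(\gamma^jz)\to0$. Letting $j\to\infty$ in
\eqref{eq:invariance}, we get $F(z)\ll y^{3/8}$ uniformly on $K$.
Parseval's identity now yields
$$
\sum_{n=1}^\infty|a(n)|^2e^{-4\pi ny}=\int_1^2|f(x+iy)|^2\,dx
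\ll y^{-\frac14}\quad\text{for }0<y\le1.
$$
Taking $y=1/X$ contradicts \eqref{eq:lower}, and the theorems follow.

\section{Proof of Proposition~\ref{prop:mod}}
We first compare the functional equation of $A(s)$ with that of a modular
form of weight $1$.

\begin{Lem}\label{lem:FE}
Assume {\rm(H)}. Then $A(s)$ continues holomorphically to a neighborhood
of $\{s\in\C:|t|\ge T_0\}$, where it has polynomial growth in vertical
strips. Moreover, there are constants $\kappa,\omega_+,\omega_-\in\C$,
with $|\omega_\pm|=1$, such that
$$
\Gamma(s)A(s)=\omega_\pm\left(\frac{q}{4\pi^2}\right)^{\frac12-s}
\Gamma(1-s)\overline{A}(1-s)
\left(1+\frac{\kappa}{s}+O(|s|^{-2})\right)
$$
for $\sigma=-\frac18$ and $\pm t\ge T_0$.
\end{Lem}
\begin{proof}
The zeros of $\Lambda(s,\pi)$ lie in $0\le\sigma\le1$, so (H) remains true
with $T_0$ decreased slightly. The two half-planes $\pm t\ge T_0$ are thus
contained in open half-planes on which every zero of $L(s,\pi)$ has order
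divisible by $k$. On each of these, $L(s,\pi)$ has a holomorphic $k$th
root that agrees with $A(s)$ for $\sigma>1$. The growth condition follows
from (i).

For $\sigma=-\frac18$ and $|t|\ge T_0$, define the continuous function
$$
R(s)=\left(\frac{q}{4\pi^2}\right)^{s-\frac12}
\frac{\Gamma(s)A(s)}{\Gamma(1-s)\overline{A}(1-s)}.
$$
Put $\delta_j=0$ for $j\le k$ and $\delta_j=1$ for $j>k$. By
\eqref{eq:FE} and the identity
$\Gamma_\R(s)\Gamma_\R(s+1)=2(2\pi)^{-s}\Gamma(s)$,
$$
R(s)^k=\epsilon\prod_{j=1}^{2k}
\frac{\Gamma_\R(s+\delta_j)}{\Gamma_\R(s+\mu_j)}
\frac{\Gamma_\R(1-s+\bar\mu_j)}{\Gamma_\R(1-s+\delta_j)}.
$$
For fixed $\mu,\mu'$, Stirling's formula gives
$$
\frac{\Gamma_\R(w+\mu)}{\Gamma_\R(w+\mu')}
=\left(\frac{w}{2\pi}\right)^{\frac{\mu-\mu'}2}
\left(1+\frac{c(\mu,\mu')}{w}+O(|w|^{-2})\right)
\quad\text{as }w\to\infty\text{ with }|\arg w|\le\tfrac{3\pi}4.
$$
We use this with $w=\pm s$. The number
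$\nu=\frac12\sum_j(\mu_j-\delta_j)$ is real, so the powers combine to give
$s^{-\nu}(-s)^\nu=e^{\mp i\pi\nu}$. Hence, for some constant $\kappa$,
$$
R(s)^k=\epsilon e^{\mp i\pi\nu}
\left(1+\frac{k\kappa}{s}+O(|s|^{-2})\right)
\quad\text{as }t\to\pm\infty.
$$
The lemma follows on taking $k$th roots, by the continuity of $R$.
\end{proof}

Let $z\in\HH$ with $C^{-1}\le|z|\le C$. We treat the case $x<0$; for
$x\ge0$ the roles of the half-planes $t>0$ and $t<0$ are exchanged. By
Mellin inversion,
$$
f(z)=\frac1{2\pi i}\int_{\Re(s)=2}\Gamma(s)A(s)(-2\pi iz)^{-s}\,ds.
$$
Here $|(-2\pi iz)^{-s}|=|2\pi z|^{-\sigma}e^{\theta t}$, where
$\theta=\arg(-iz)\in(0,\frac\pi2)$. For $-\frac18\le\sigma\le2$, this is
$O_C(1)$ when $t\le T_0$, and $O_C(e^{\pi t/2})$ when $t\ge T_0$.

The part of the integral with $t\le T_0$ is therefore $O_C(1)$. Since
$\theta<\frac\pi2$, we may move the remaining part to the half-line
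$\sigma=-\frac18$, $t\ge T_0$, and the horizontal segment at height $T_0$
contributes $O_C(1)$. On that half-line we insert the formula of
Lemma~\ref{lem:FE}. There we have $\overline{A}(1-s)\ll1$ and
$\Gamma(1-s)\ll t^{5/8}e^{-\pi t/2}$, so the error term contributes
$$
\ll_C\int_{T_0}^\infty t^{\frac58-2}\,dt\ll1.
$$
In the main terms we restore the range $t\le T_0$, again at a cost of
$O_C(1)$.

Now put $z'=-1/(qz)$, and note that
$$
\left(\frac{q}{4\pi^2}\right)^{\frac12-s}(-2\pi iz)^{-s}
=\frac{i}{\sqrt{q}\,z}(-2\pi iz')^{s-1}.
$$
Replacing $s$ by $1-s$, we arrive at
\begin{align*}
f(z)&=\frac{i\omega_+}{\sqrt{q}\,z}\cdot\frac1{2\pi i}
\int_{\Re(s)=\frac98}\bigl(\Gamma(s)-\kappa\Gamma(s-1)\bigr)
\overline{A}(s)(-2\pi iz')^{-s}\,ds+O_C(1)\\
&=\frac{i\omega_+}{\sqrt{q}\,z}\left(f^*(z')
+\frac{\kappa}{2\pi iz'}\sum_{n=1}^\infty\frac{\overline{a(n)}}{n}e(nz')
\right)+O_C(1).
\end{align*}
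Finally, $|z'|\asymp_C1$ and $\Im(z')\asymp_Cy$, so that
$e(nz')\ll_C(ny)^{-1/8}$. Since $\sum_n|a(n)|n^{-9/8}$ converges, the last
sum is $O_C(y^{-1/8})$. As $y\le C$, this proves the proposition.

\section{Proof of Propositions~\ref{prop:decay} and \ref{prop:twists}}
For $\alpha\in\Q$ and a Dirichlet character $\xi$, not necessarily
primitive, we define
$$
A(s,\alpha)=\sum_{n=1}^\infty a(n)e(n\alpha)n^{-s}
\quad\text{and}\quad
A_\xi(s)=\sum_{n=1}^\infty a(n)\xi(n)n^{-s}
\quad\text{for }\sigma>1.
$$
In that half-plane,
\begin{equation}\label{eq:mellin}
(2\pi)^{-s}\Gamma(s)A(s,\alpha)=\int_0^\infty f(\alpha+iy)y^s\frac{dy}y.
\end{equation}
We write $d\mid c^\infty$ to mean that every prime factor of $d$ divides
$c$.

\begin{Lem}\label{lem:expansion}
Let $\alpha\in\Q$, and let $c$ be a positive integer with $c\alpha\in\Z$.
Then, for $\sigma>1$,
\begin{equation}\label{eq:expansion}
A(s,\alpha)=\sum_{\xi\bmod c}E_\xi(s)A_\xi(s),\quad\text{where}\quad
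E_\xi(s)=\frac1{\varphi(c)}\sum_{d\mid c^\infty}\frac{a(d)}{d^s}
\sum_{h\bmod c}\overline{\xi(h)}e(dh\alpha).
\end{equation}
There is a number $\sigma_c\in(\frac18,\frac12)$ such that every $E_\xi$
converges absolutely for $\sigma>\sigma_c$. Moreover, $A_\xi(s)^k$ is the
product of $L(s,\pi\otimes\xi)$ and a Dirichlet polynomial with no zeros
in $\sigma\ge\frac12$.
\end{Lem}
\begin{proof}
Write each $n$ as $dn'$ with $d\mid c^\infty$ and $(n',c)=1$, and expand
the function $n'\mapsto e(dn'\alpha)$ on $(\Z/c\Z)^\times$ in characters.
This gives \eqref{eq:expansion}. By (ii), the power series
$\sum_\nu a(p^\nu)w^\nu=\prod_j(1-\beta_j(p)w)^{-1/k}$ has radius of
convergence greater than $p^{-1/2}$ for each $p\mid c$, which gives
$\sigma_c$. Lastly, $A_\xi(s)^k$ is $L(s,\pi\otimes\xi)$ with the Euler
factors at the primes $p\mid c$ removed, so the final assertion follows
from (ii) applied to $\pi\otimes\xi$.
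\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
By hypothesis, $f(\alpha+iy)\ll y^{-1/2}$ as $y\to0^+$. Hence, by
\eqref{eq:mellin}, $A(s,\alpha)$ continues holomorphically to
$\sigma>\frac12$. With the notation of Lemma~\ref{lem:expansion}, consider
the monic polynomial
$$
P(W,s)=\prod_{(\zeta_\xi)}
\Bigl(W-\sum_{\xi\bmod c}\zeta_\xi E_\xi(s)A_\xi(s)\Bigr),
$$
where each $\zeta_\xi$ runs independently through the $k$th roots of
unity. By symmetry, its coefficients are polynomials in the functions
$E_\xi(s)^kA_\xi(s)^k$. By the lemma and (i), they are therefore
holomorphic for $\sigma>\frac12$, and $O(|s|^B)$ uniformly in that
half-plane, for some $B>0$. The identity $P(A(s,\alpha),s)=0$ holds for
$\sigma>1$, and so for $\sigma>\frac12$. The roots of a monic polynomial
are bounded by one plus the largest modulus of a coefficient, so
$s^{-B}A(s,\alpha)$ is bounded on the whole half-plane $\sigma>\frac12$.

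By Fatou's theorem, $A(s,\alpha)$ has boundary values
$A(\frac12+it,\alpha)$ for almost all $t$. Write
$-2\pi i(z-\alpha)=re^{i\theta}$ with $|\theta|<\frac\pi2$. For any
$\sigma_1>\frac12$ we have
$$
f(z)=\frac1{2\pi i}\int_{\Re(s)=\sigma_1}
\Gamma(s)A(s,\alpha)(re^{i\theta})^{-s}\,ds.
$$
Letting $\sigma_1\to\frac12$ and using dominated convergence, we obtain
$$
F(z)\le\sqrt{r}\,|f(z)|=\frac1{2\pi}\left|\int_\R
\Gamma(\tfrac12+it)A(\tfrac12+it,\alpha)e^{\theta t}r^{-it}\,dt\right|.
$$
In a fixed sector, $\theta$ is confined to a compact subinterval of
$(-\frac\pi2,\frac\pi2)$, so the functions
$\Gamma(\frac12+it)A(\frac12+it,\alpha)e^{\theta t}$ lie in a compact
subset of $L^1(\R)$. The Riemann--Lebesgue lemma holds uniformly on such
a set, and therefore $F(z)\to0$ as $r\to0$.
\end{proof}

For the rest of this section we assume (H) and $q\in\Z$. We fix a
primitive character $\chi$ of conductor $m$ coprime to $N$, and put
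$c=qm$. Implied constants may depend on $m$, but $T_0$ does not.

\begin{Lem}\label{lem:continuation}
$A(s,1/c)$ continues holomorphically to
$\{s\in\C:\sigma>\frac18,\ t>T_0\}$.
\end{Lem}
\begin{proof}
Let $z=1/c+iy$ with $y$ small. Then
$$
\frac1z=c+O(y)\quad\text{and}\quad-\frac1{qz}=-m+imcy+O(y^2).
$$
The convergence of $\sum_n|a(n)|n^{-9/8}$ shows that
$f^*(w)\ll\Im(w)^{-9/8}$ and $(f^*)'(w)\ll\Im(w)^{-17/8}$ on $\HH$. Since
$f^*$ has period $1$, Proposition~\ref{prop:mod} gives
$$
f(1/c+iy)=\frac{\omega c}{\sqrt{q}}f^*(imcy)+O(y^{-\frac18})
\quad\text{as }y\to0^+.
$$
Both $f(1/c+iy)$ and $f^*(imcy)$ decay exponentially as $y\to\infty$.
Taking Mellin transforms as in \eqref{eq:mellin}, we see that
$$
A(s,1/c)-\frac{\omega c}{\sqrt{q}}(mc)^{-s}\overline{A}(s)
$$
continues holomorphically to $\sigma>\frac18$. By Lemma~\ref{lem:FE},
$\overline{A}(s)$ is holomorphic for $t>T_0$.
\end{proof}

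Call two characters $\xi,\xi'$ modulo $c$ equivalent if
$\pi\otimes\xi\cong\pi\otimes\xi'$, in which case $A_\xi=A_{\xi'}$. Let
$\xi_1,\ldots,\xi_J$ represent the equivalence classes. The next lemma is
a case of the linear independence of multiplicative functions (cf.\
\cite{KMP}), and we include the short proof.

\begin{Lem}\label{lem:independence}
Let $D_1,\ldots,D_J$ be Dirichlet series supported on the integers
$d\mid c^\infty$ and absolutely convergent for $\sigma>1$. If
$\sum_jD_jA_{\xi_j}=0$, then $D_j=0$ for every $j$.
\end{Lem}
\begin{proof}
Put $g_j(n)=a(n)\xi_j(n)$. On comparing coefficients at the integers $dn$
with $d\mid c^\infty$ fixed and $(n,c)=1$, we see that it is enough to
show that the $g_j$ are linearly independent over $\C$.

Suppose not. Among all relations $\sum_{j\in\mathcal{J}}c_jg_j(n)=0$ with
$\mathcal{J}\ne\emptyset$ and all $c_j\ne0$ that hold for every $n$
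coprime to some positive integer $P$, choose one with $\#\mathcal{J}$
minimal. Since $g_j(1)=1$, the set $\mathcal{J}$ has two distinct elements
$j_1,j_2$. By (v), there is a power $p^\nu$ of a prime $p\nmid cP$ with
$g_{j_1}(p^\nu)\ne g_{j_2}(p^\nu)$. By multiplicativity,
$$
\sum_{j\in\mathcal{J}}c_j\bigl(g_j(p^\nu)-g_{j_1}(p^\nu)\bigr)g_j(n)=0
\quad\text{whenever }(n,pP)=1.
$$
This is a shorter non-trivial relation, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twists}]
Apply Lemma~\ref{lem:expansion} with $\alpha=1/c$, and let $E_j$ be the
sum of $E_\xi$ over the class of $\xi_j$, so that
\begin{equation}\label{eq:classes}
A(s,1/c)=\sum_{j=1}^JE_j(s)A_{\xi_j}(s).
\end{equation}
We claim that $\pi\otimes\xi_j$ is divisible above $T_0$ whenever $E_j$ is
not identically zero.

By Lemmas~\ref{lem:expansion} and \ref{lem:continuation}, the functions
$A(s,1/c)$, $E_j(s)$ and $A_{\xi_j}(s)^k$ are holomorphic on
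$$
\Omega=\{s\in\C:\sigma>\sigma_c,\ t>T_0\}.
$$
Let $\rho\in\Omega$ with $\Re(\rho)\ge\frac12$, and let $n_j$ be the order
of $L(s,\pi\otimes\xi_j)$ at $\rho$. This is also the order of
$A_{\xi_j}(s)^k$ there. Choose a loop in $\Omega$ that starts at a point
with $\sigma>1$, follows a path to a small circle around $\rho$, goes once
around the circle, and returns by the same path. We may arrange that the
loop avoids the zeros of all the $A_{\xi_j}(s)^k$, and that the circle
encloses none of them other than $\rho$. Analytic continuation along this
loop multiplies $A_{\xi_j}$ by $e(n_j/k)$, and does not change $A(s,1/c)$
or $E_j$. Comparing with \eqref{eq:classes}, we get
$$
\sum_{j=1}^J\bigl(e(n_j/k)-1\bigr)E_j(s)A_{\xi_j}(s)=0
$$
near the base point, and hence for all $\sigma>1$. By
Lemma~\ref{lem:independence}, $k\mid n_j$ whenever $E_j\ne0$. By
\eqref{eq:FE}, (iii) and (H), the map $\rho\mapsto1-\bar\rho$ preserves
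the order of $L(s,\pi\otimes\xi_j)$ in the half-plane $t>T_0$. This takes
care of the zeros with $\Re(\rho)<\frac12$, and proves the claim.

It remains to find a class with $E_j\ne0$ that contains a character
$\psi\chi$. Since $(q,m)=1$, every character modulo $c$ is uniquely a
product $\psi'\chi'$ of characters modulo $q$ and $m$. If $\psi'\chi'$ is
equivalent to $\psi\chi$, then $\pi$ is isomorphic to its twist by
$\bar\psi\psi'\bar\chi\chi'$. At each prime $p\mid m$ the local component
$\pi_p$ is unramified, and its twist by a ramified character is ramified,
so we must have $\chi'=\chi$. Thus $\{\psi\chi:\psi\bmod q\}$ is a union
of classes. By \eqref{eq:expansion}, the constant term of
$\sum_{\psi\bmod q}E_{\psi\chi}$ is
$$
\frac1{\varphi(m)}\sum_{\substack{h\bmod c\\h\equiv1\bmod q}}
\overline{\chi(h)}e(h/c)
=\frac{e(\bar{m}/q)}{\varphi(m)}\sum_{h\bmod m}
\overline{\chi(h)}e(h\bar{q}/m),
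$$
where $m\bar{m}\equiv1\pmod{q}$ and $q\bar{q}\equiv1\pmod{m}$. As $\chi$
is primitive, the last sum has modulus $\sqrt{m}$. Hence $E_j\ne0$ for one
of the classes in question.
\end{proof}

\section{Proof of Proposition~\ref{prop:sieve}}
Put $\eta=(\log Q)^{-1/4}$ and $T=4\log\log Q$, and take $Q$ so large that
$T>T_0+1+\max_j|\Im(\mu_j)|$. We work in the rectangle
$$
\mathcal{R}=\{s\in\C:-1\le\sigma\le3,\ T\le t\le3T\}.
$$
Let $\chi\in\mathcal{F}(Q)$. By (iv), $A_\chi(s)^k=L(s,\pi\otimes\chi)$,
so $A_\chi(s)$ and $\overline{A}_\chi(1-s)=\overline{A_\chi(1-\bar{s})}$
continue holomorphically to $t>T_0$. Put
$Y_\chi(s)=A_\chi(s)/\overline{A}_\chi(1-s)$. By the functional equation
for $\pi\otimes\chi$, the function $Y_\chi(s)^k$ has no zeros or poles in
$\mathcal{R}$. Hence $Y_\chi$ is holomorphic there, and (iii), (iv) and
Stirling's formula give
\begin{equation}\label{eq:Y}
|Y_\chi(s)|\asymp(QT)^{1-2\sigma}\quad\text{for }s\in\mathcal{R}.
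\end{equation}
Define
$$
G_\chi(s)=A_\chi(s)-Y_\chi(s)\sum_{n\le Q^2}\overline{a(n)\chi(n)}\,n^{s-1}.
$$
We write $\|w_\chi\|=(\sum_{\chi\in\mathcal{F}(Q)}|w_\chi|^2)^{1/2}$. The
large sieve inequality \cite[Theorem~7.13]{IK} implies that
\begin{equation}\label{eq:LS}
\Bigl\|\sum_{n\le X}c_n\chi(n)\Bigr\|^2\ll(X+Q^2)\sum_{n\le X}|c_n|^2
\quad\text{for all }X\ge1\text{ and }c_n\in\C.
\end{equation}

When $\sigma=-1$ we have
$G_\chi(s)=Y_\chi(s)\sum_{n>Q^2}\overline{a(n)\chi(n)}\,n^{s-1}$. By
\eqref{eq:LS} and \eqref{eq:upper}, the part of this sum with $X<n\le2X$
has norm $O(\eta/X)$ for any $X\ge Q^2$. Summing dyadically and using
\eqref{eq:Y}, we get
\begin{equation}\label{eq:left}
\|G_\chi(s)\|\ll\eta QT^3\quad\text{for }s\in\mathcal{R},\ \sigma=-1.
\end{equation}
When $2\le\sigma\le3$, the same estimates show that the sum over
$n\le Q^2$ has norm $O(\eta Q^{2\sigma})$, so that
\begin{equation}\label{eq:right}
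\|G_\chi(s)-A_\chi(s)\|\ll\eta Q
\quad\text{for }s\in\mathcal{R},\ 2\le\sigma\le3.
\end{equation}
In this range we also have $|A_\chi(s)|\asymp1$, by the absolute
convergence of the series for $\log L(s,\pi)$. In particular,
$\|G_\chi(s)\|\ll Q$ when $\sigma=3$. Finally, (iv), \eqref{eq:Y} and
trivial estimates give $\|G_\chi(s)\|\ll Q^{O(1)}$ throughout
$\mathcal{R}$.

Now consider
$$
H_\chi(s)=G_\chi(s)\,\eta^{\frac{s-3}4}
\exp\!\left(-\cos\frac{s-1-2iT}2\right).
$$
On $\mathcal{R}$ we have
$$
\Re\!\left(\cos\frac{s-1-2iT}2\right)
=\cos\frac{\sigma-1}2\,\cosh\frac{t-2T}2\ge\frac14e^{|t-2T|/2}.
$$
The last factor in $H_\chi$ therefore has modulus at most $1$ on
$\mathcal{R}$, and at most $\exp(-\frac14\log^2Q)$ on its horizontal
sides. Together with \eqref{eq:left} and the bounds following
\eqref{eq:right}, this shows that $\|H_\chi(s)\|\ll QT^3$ on the boundary
of $\mathcal{R}$. Since $\|H_\chi(s)\|^2$ is subharmonic, the same bound
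holds at $s=2+2iT$, that is,
$$
\|G_\chi(2+2iT)\|\ll\eta^{\frac14}QT^3.
$$
By \eqref{eq:right}, we conclude that
$$
\#\mathcal{F}(Q)\ll\|A_\chi(2+2iT)\|^2\ll\eta^{\frac12}Q^2T^6
\ll\frac{Q^2(\log\log Q)^6}{(\log Q)^{1/8}},
$$
which is the assertion of the proposition.

\end{document}
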